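\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\nbf}[1]{\bigbreak\noindent\textbf{#1.}}
\newcommand{\nit}[1]{\smallbreak\noindent\textit{#1.}}
\newcommand{\qed}{\hfill$\square$\medbreak}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\begin{document}

\title{\bf Small Nijenhuis Tensors\\[3pt] on Closed Almost Complex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\nit{Abstract} Every almost complex structure on a closed manifold is shown to
be homotopic to one whose Nijenhuis tensor is arbitrarily small in the $C^0$
norm of a fixed Riemannian metric. This answers a question of Fernandez, Shin
and Wilson in all dimensions. The proof gathers the torsion into cells that
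carry triangular coframes, and then contracts each cell along a field of
complex lines.\medbreak

\nit{AMS classification} 53C15; 32Q60, 58J99, 57R52.

\subsection*{Introduction}

Let $M$ be a closed manifold of dimension $2n$ with an almost complex
structure $J$. The structure comes from a holomorphic atlas exactly when its
Nijenhuis tensor $N$ is zero. In the presence of a compatible metric, $N$
carries the same information as the first two Gray--Hervella components
$W_1,W_2$ of $\nabla J$ \cite{GH}. For $n=2$ there are manifolds on which no
choice of $J$ has $N=0$ \cite{VdV}. For $n\ge3$, Yau's Problem~52 asks for a
proof that there are none \cite{Y}. That problem remains open, notwithstanding
the recent construction of complex structures on $S^6$ (see \cite{En}).

Fernandez, Shin and Wilson \cite{FSW} proposed an approximate version: once a
norm has been fixed, does every compact almost complex manifold carry almost
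complex structures with arbitrarily $C^0$--small Nijenhuis tensor? They found,
with the aid of a computer, invariant families with $N\to0$ on certain
nilmanifolds and solvmanifolds of dimensions 4 and 6, and left the general
question open. In this paper, we show that the answer is yes. Given any metric
$g$ and any $\eps>0$, \textit{every homotopy class} of almost complex
structures on $M$ contains one with $|N|_g<\eps$ at all points. The same bound
holds for a compatible metric with the volume form of $g$, and $N$ can be made
to vanish outside a set of volume less than $\eps$.

The earlier general results known to us change either the metric or the type
of norm. Shin \cite{Sh}, using the embeddings of Demailly and Gaussier
\cite{DG} and $h$--principle methods, made $N$ small relative to the metric on
the graph of a function $M\to\R$ that depends on $\eps$. Evans \cite{Ev}
proved that the $L^2$ norm of $N$ has infimum zero among the structures
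compatible with a rational symplectic form. Further results for some
symplectic 6--manifolds come from the Type~IIA flow \cite{FPPZ}. The
restriction on the metric is essential to the problem, since enlarging $g$ by
a constant factor makes any Nijenhuis tensor small.

Our coframes resemble those of Abbena, Garbiero and Salamon \cite{AGS}.
They read off the torsion of an almost Hermitian structure from the exterior
derivatives of a basis of $(1,0)$--forms, and they exploit the triangular shape
that nilpotency gives to these derivatives. Their model is the Iwasawa
manifold, on which all but the last of the basic forms are closed. We set up
our formalism in \S1. In \S2, we show that when all but the last of the
$(1,0)$--forms are closed on a cell, a compactly supported Nijenhuis tensor can
be made as small as we please by a diffeomorphism of the cell.

A general almost complex manifold has no coframes of this kind, so they have to
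be manufactured. We take as our coframe the covariant derivative of a small,
rapidly oscillating section of a complex vector bundle. Its exterior
derivative is the curvature applied to the section, and is therefore small.
Such a coframe must degenerate somewhere, and the purpose of \S3 is to confine
the degeneracy to disjoint cells in which only the last form needs repair. This
is done once and for all on the product of $M$ with a torus, so that the
estimates do not depend on the frequency of oscillation. The theorem is proved
in \S4, and \S5 contains some consequences and limitations.

Several of the devices are borrowed. The use of fast variables and rank--one
steps comes from Gromov's convex integration \cite{Gr}. The sawtooth functions
with small disjoint defects are modelled on the wrinkles of Eliashberg and
Mishachev \cite{EM}, and the disjoint cross--sections of a flow on those of
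\cite{BW}. The spirals of \S2 are due to Nash \cite{Na}. Everything needed from
these sources is proved below.

\subsection*{1.~Coframes and the Nijenhuis tensor}

All objects are smooth. Our convention is
\[N(X,Y)=[JX,JY]-[X,Y]-J[JX,Y]-J[X,JY],\]
and $|N|_g$ denotes the maximum of $|N(X,Y)|$ over unit vectors at a given
point. Since $N=0$ on a surface, we suppose that $n\ge2$.

Let $E$ be a complex vector bundle of rank $n$ over $M$. By a \textit{coframe}
we mean an $E$--valued 1--form $\alpha$ that is a real isomorphism $T_xM\to
E_x$ at every point. It determines the almost complex structure
\[J=\alpha^{-1}\circ i\circ\alpha,\]
and homotopic coframes determine homotopic structures. The components
$\alpha^1,\ldots,\alpha^n$ of $\alpha$ in a local complex frame of $E$ are a
basis of $(1,0)$--forms.

\nbf{Lemma 1} Let $\nabla$ be any complex--linear connection on $E$, and let
$T=d^\nabla\alpha$. Then
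\begin{equation}\label{N}
\alpha\bigl(N(X,Y)\bigr)=T(X,Y)-T(JX,JY)+iT(JX,Y)+iT(X,JY).
\end{equation}

\nit{Proof} Substitute
$\alpha([X,Y])=\nabla_X(\alpha Y)-\nabla_Y(\alpha X)-T(X,Y)$ into each of the
four terms of $\alpha(N(X,Y))$. As $\alpha J=i\alpha$ and $\nabla$ commutes
with $i$, the covariant derivatives cancel in pairs.\qed

The right--hand side of (\ref{N}) is $4T^{0,2}$. For the trivial connection of a
local frame, it is the part of $d\alpha^j$ that survives wedging with
$\alpha^1\wedge\cdots\wedge\alpha^n$, as in \cite[\S3]{AGS}. We shall use the
freedom to change the connection. In particular, $J$ is integrable wherever
the components of $\alpha$ in \textit{some} frame are closed.

\nbf{Lemma 2} Let $z^1,\ldots,z^{n-1}$ be $J$--holomorphic functions with
independent differentials, and let $L$ be the common kernel of the $dz^j$. Then
\begin{equation}\label{tri}
JL=L,\qquad N(X,Y)\in L\ \hbox{ for all }X,Y,\qquad N(L,L)=0.
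\end{equation}

\nit{Proof} The first assertion is clear. Locally, complete
$dz^1,\ldots,dz^{n-1}$ to a basis of $(1,0)$--forms and apply Lemma~1 with the
trivial connection. This gives $dz^j(N(X,Y))=0$. Finally, $L$ has real rank 2
and $N(X,JX)=-JN(X,X)=0$.\qed

\subsection*{2.~Contracting a field of complex lines}

A \textit{box} is a product of compact intervals of positive length. In this
section, norms and volumes are Euclidean, and we write
$\C^n=\R^{2n-2}\times\R^2$. The second factor is the common kernel $L$ of
$dz^1,\ldots,dz^{n-1}$. The conditions (\ref{tri}) suggest that $N$ will
decrease if we shrink $L$ and stretch the first factor. There is room to do so
inside a fixed box, provided the first factor is coiled up.

\nbf{Lemma 3} Let $B\subset\R^{2n-2}$ be a box, $U\subset\R^{2n}$ a non--empty
open set and $\Lambda\ge1$. Suppose that $B\times\{c\}\subset U$ for some $c$.
Then there is an embedding $\gamma\colon B\to U$ such that
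\[\Lambda|X|\le|d\gamma(X)|\le2\Lambda|X|\quad\hbox{for all }X.\]

\nit{Proof} Let $x_1,\ldots,x_{2n-2}$ be the coordinates on $B$, and let
$\gamma_0(x)=(x,c)$. Given an embedding $\gamma_{j-1}$, choose an orthonormal
frame $\nu_1,\nu_2$ of its normal bundle, and set
\[\gamma_j=\gamma_{j-1}+\frac\Lambda\lambda
\bigl(\cos(\lambda x_j)\,\nu_1+\sin(\lambda x_j)\,\nu_2\bigr).\]
For large $\lambda$ this is a section of a tubular neighbourhood of
$\gamma_{j-1}$, and so an embedding in $U$. Its induced metric is that of
$\gamma_{j-1}$ plus $\Lambda^2dx_j^2+O(1/\lambda)$. After $2n-2$ steps, the
metric is as close as we wish to $1+\Lambda^2$ times the Euclidean one.\qed

\nbf{Proposition 1} Let $U$ be the interior of a box in $\C^n$. Let $J$ be an
almost complex structure on $U$ for which $z^1,\ldots,z^{n-1}$ are holomorphic
and $N$ has compact support $S$. There is a constant $C$ with the following
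property. For every $\Lambda\ge1$, some diffeomorphism $\psi$ of $U$, joined to
the identity by a compactly supported isotopy, satisfies
\[|\psi_*N|\le C/\Lambda,\qquad |\psi_*J|\le C\ \hbox{ on }\psi(S),\qquad
\vol\psi(S)\le1/\Lambda.\]

\nit{Proof} Choose a box $B\times B'\subset U$ with $S$ in its interior, and a
bound $C_0$ for $|N|$ and $|J|$ on $S$. Take $\gamma$ from Lemma~3, with an
orthonormal normal frame $\nu_1,\nu_2$, and define
\[\psi(x,p)=\gamma(x)+\rho\,\bigl(p_1\nu_1(x)+p_2\nu_2(x)\bigr),\qquad
(x,p)\in B\times B'.\]
For small $\rho\in(0,1)$, this is an embedding in $U$ whose image has volume at
most $1/\Lambda$. We order $\nu_1,\nu_2$ so that it preserves orientation. The
disc theorem \cite{Pa} states that two orientation--preserving embeddings of a
closed ball in a connected oriented manifold differ by a compactly supported
ambient isotopy. Applying it to a smooth convex body lying between $S$ and
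$B\times B'$, we extend $\psi$ from that body to a diffeomorphism of the
required kind.

Now work at a point of $S$. The differential $d\psi$ maps $L$ onto the normal
plane of $\gamma$, multiplying lengths by $\rho$. For $X\in\R^{2n-2}$ and $\rho$
small enough, we have $|d\psi(X)-d\gamma(X)|\le\frac12|X|$. In particular,
$|d\psi|\le4\Lambda$. Let $V$ be a unit vector, and write $d\psi^{-1}(V)=X+Y$
with $X\in\R^{2n-2}$ and $Y\in L$. The components of $V$ tangent and normal to
$\gamma$ give, in turn,
\[|X|\le2/\Lambda,\qquad |Y|\le2/\rho.\]
If $V'$ is a second unit vector, (\ref{tri}) yields
\[\begin{array}{rcl}
|(\psi_*N)(V,V')|&=&\rho\,|N(X,X')+N(X,Y')+N(Y,X')|\\[4pt]
&\le&\rho\,C_0\bigl(4/\Lambda^2+8/(\Lambda\rho)\bigr)\ \le\ 12C_0/\Lambda.
\end{array}\]
Since $JY\in L$, we also have $|(\psi_*J)V|\le4\Lambda C_0|X|+\rho C_0|Y|\le
10C_0$.\qed

Nothing is asserted about $\psi$ away from $S$, where it may distort lengths
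enormously. It is therefore important that $N$ be \textit{exactly} zero on
$U\setminus S$.

\subsection*{3.~A periodic model}

Let $J_0$ be an almost complex structure on the closed manifold $M$. From now
on, $E$ is the complex bundle $(TM,J_0)$, and $\alpha_0\colon TM\to E$ is the
identity. Fix an embedding $\varphi=(\varphi_1,\ldots,\varphi_m)\colon
M\to\R^m$. Because $d\varphi$ is injective, there are sections $f_k$ of $E$
such that
\begin{equation}\label{a0}
\alpha_0=\sum_{k=1}^m f_k\,d\varphi_k.
\end{equation}

Consider the compact manifold
\[P=M\times(\R^m/\Z^m),\]
with points $(x,y)$. We pull back $TM$, $T^*M$ and $E$ to $P$ without changing
their names. A vector $X\in T_xM$ determines the vector $\sum_k
d\varphi_k(X)\,\partial/\partial y_k$ at $(x,y)$. In this way, $TM$ is
identified with the tangent bundle of a foliation of $P$, whose leaves are
linear and lie in the tori $x=\hbox{const}$. Differentiation along the leaves
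is given by
\[Dh=\sum_{k=1}^m\frac{\partial h}{\partial y_k}\,d\varphi_k.\]
This makes sense for sections of $E$ over $P$ as well as for functions, since
$x$ is held fixed. Sections that depend only on $x$ behave as constants, and
$Dy_k=d\varphi_k$ for any local branch of $y_k$.

A \textit{brick} is a compact set $b\subset P$, equipped with\smallbreak

\noindent(i) a chart $(w,s)$ with values in $\C^n\times\R^m$, defined near $b$,
which satisfies $Ds=0$ and maps $b$ onto a product $R\times Q$ of
boxes;\smallbreak

\noindent(ii) a complex frame $(e_1,\ldots,e_n)$ of $E$, defined over an open
subset of $M$ that contains the projection of $b$.\smallbreak

\noindent Observe that $Dw\colon TM\to\C^n$ is then an isomorphism at each
point of $b$. We write $e_n^b$ for the last vector of the frame when the brick
needs to be specified.

\nbf{Proposition 2} There exist a section $W$ of $E$ over $P$, finitely many
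disjoint bricks, and for each brick $b$ a real function $u_b$ defined near $b$
and a real section $\mu_b$ of $T^*M$ supported in $\inn b$, with two
properties. First,
\begin{equation}\label{brick}
DW=\sum_{j=1}^n e_j\,Dw^j+e_n\,Du_b\qquad\hbox{on }b.
\end{equation}
Second, the homomorphism
\begin{equation}\label{A}
A=DW+\sum_b e_n^b\,\mu_b\ \colon\ TM\longrightarrow E
\end{equation}
is invertible at every point of $P$, and is homotopic to $\alpha_0$ through
such homomorphisms.

\nit{Proof} We shall replace the forms $d\varphi_k$ in (\ref{a0}), one at a
time, by forms $Dh_k$, where $h_k$ is a real function on $P$. Put
\[F_k=\sum_{l\le k}f_l\,Dh_l+\sum_{l>k}f_l\,d\varphi_l.\]
We prove by induction on $k$ that the assertions hold with $F_k$ in place of
$DW$, and we denote the corresponding homomorphism (\ref{A}) by $A_k$. For
$k=0$ no bricks are needed. For $k=m$ we obtain the Proposition, with
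$W=\sum_l f_lh_l$.

Assume that stage $k-1$ is complete, and let $K$ be the union of its bricks.
Set $\xi=A_{k-1}^{-1}f_k$, and regard it as a vector field along the leaves.
Each brick has a simply connected neighbourhood, so there is a function $h^0$
on $P$ that agrees with a branch of $y_k$ near each of them. The set
\[Z=\bigl\{1+(Dh^0-d\varphi_k)(\xi)\le0\bigr\}\]
is compact and disjoint from $K$. Neither $\xi$ nor $f_k$ vanishes on it.

\nit{Charts} Near a point of $Z$, choose a frame of $E$, depending only on $x$,
with $e_n=f_k$. Let $w$ be the $\C^n$--valued function formed by the components
of
\[\sum_{l<k}f_lh_l+\sum_{l\ge k}f_ly_l\]
in this frame. Off $K$, we have $A_{k-1}=F_{k-1}=\sum_je_jDw^j$, so $Dw$ is
invertible. Adjoining local first integrals $s$ of the foliation gives a chart
$(w,s)$, in which
\[\xi=\partial/\partial t,\qquad t=\operatorname{Re}w^n.\]
Let $c$ stand for all the remaining real coordinates. We may choose finitely
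many such charts, whose domains are open boxes $\tilde I_i\times\tilde C_i$ in
the variables $(t,c)$ and are disjoint from $K$, together with boxes $I_i\times
C_i$ inside them that cover $Z$.

\nit{New bricks} A \textit{plate} in the $i$th chart is a set $\{\tau\}\times
C'$, where $\tau\in\tilde I_i$ and $C'\subset\tilde C_i$ is a box. We claim
that there is a finite family of \textit{disjoint} plates such that, for each
$i$, the interiors of the boxes $C'$ belonging to the $i$th chart cover $C_i$.

Suppose that the plates in the earlier charts have been chosen. They are
compact and transverse to $\xi$, so for each $c\in C_i$ they meet
$I_i\times\{c\}$ in a finite set. Hence there is a plate $\{\tau\}\times C'$
that avoids them and has $c\in\inn C'$. Finitely many of these suffice to cover
$C_i$, and a small change makes their heights $\tau$ distinct. This proves the
claim.

For small $\eta>0$, the thickened plates
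\[b=[\tau-2\eta,\tau+2\eta]\times C'\]
are disjoint from each other and from $K$. They are our new bricks.

\nit{Sawtooth functions} For each new brick $b$, belonging to the $i$th chart,
choose a function $\chi_b(c)\ge0$ supported in $\inn C'$. Do this so that the
sets $\{\chi_b>0\}$ still cover $C_i$. Choose also a function $g_b(t)$ with
compact support in $\tilde I_i$, such that
\[g_b'\ge0\ \hbox{ off }(\tau-\eta,\tau+\eta),\qquad
g_b'>0\ \hbox{ on }I_i\setminus(\tau-\eta,\tau+\eta).\]
Extend each product $\chi_bg_b$ to $P$ by zero, and let $K'$ be the union of
the compact sets $[\tau-\eta,\tau+\eta]\times\supp\chi_b$. Outside $K'$, all
the derivatives $\xi(\chi_bg_b)$ are non--negative. On $Z\setminus K'$, their
sum is bounded below by a positive constant. If $r$ is large, it follows that
\[h_k=h^0+r\sum_b\chi_bg_b\]
satisfies $1+(Dh_k-d\varphi_k)(\xi)>0$ on $P\setminus K'$.

For each new brick, set $\mu_b=\kappa_b\,Dt$, where $\kappa_b\ge0$ is supported
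in $\inn b$ and is large on $K'\cap b$. The real form
\[\theta=Dh_k-d\varphi_k+\sum_{b\ \rm new}\mu_b\]
then has $1+\theta(\xi)>0$ throughout $P$, and
\[A_k=A_{k-1}+f_k\,\theta=A_{k-1}\circ(1+\xi\otimes\theta).\]
For $0\le a\le1$, the determinant of $1+a\,\xi\otimes\theta$ is
$1+a\theta(\xi)>0$. Thus $A_k$ is invertible and homotopic to $A_{k-1}$.

On the old bricks $Dh_k=d\varphi_k$, so $F_k=F_{k-1}$ and (\ref{brick})
persists. On the new ones, (\ref{brick}) holds with $u_b=h_k-y_k$.\qed

\subsection*{4.~Small torsion in every homotopy class}

We can now state the main result.

\nbf{Theorem 1} Let $J_0$ be an almost complex structure on a closed manifold
$M$. Let $g$ be any Riemannian metric on $M$, and let $\eps>0$. There is an
almost complex structure $J$, homotopic to $J_0$, whose Nijenhuis tensor has
the following properties.\smallbreak

\noindent(i) $|N|_g<\eps$ at every point.\smallbreak

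\noindent(ii) $|N|_h<\eps$ at every point, where $h$ is a metric compatible
with $J$ that has the same volume form as $g$.\smallbreak

\noindent(iii) The support of $N$ has volume less than $\eps$.\medbreak

To begin the proof, choose a finite disjoint union $G$ of closed balls in $M$
with $\vol(M\setminus G)<\eps/4$. As $E$ is trivial near $G$, it has a
complex--linear connection $\nabla$ whose curvature $\Theta$ vanishes on $G$.
Fix also a Hermitian metric on $E$ and the data of Proposition~2. For
$\delta>0$, define
\[\iota\colon M\to P,\qquad\iota(x)=\bigl(x,\varphi(x)/\delta\bigr).\]
Below, $O(\delta^k)$ refers to the fixed metrics on $M$ and $E$, and the
implied constants are independent of $\delta$, which is taken to be small. The
chain rule gives
\begin{equation}\label{chain}
d(\delta\,v\circ\iota)=(Dv)\circ\iota+O(\delta)
\end{equation}
for any fixed function $v$ defined near a compact subset of $P$. In the same
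way, the section $\sigma=\delta\,W\circ\iota$ of $E$ satisfies
\begin{equation}\label{sigma}
\sigma=O(\delta),\qquad\nabla\sigma=(DW)\circ\iota+O(\delta),\qquad
d^\nabla(\nabla\sigma)=\Theta\sigma=O(\delta).
\end{equation}

\nbf{The cells} In each brick $b=R\times Q$, choose boxes $R'\subset\inn R''$,
$R''\subset\inn R$ and $Q'\subset\inn Q$, such that $\mu_b$ is supported in the
interior of $R'\times Q'$. Near $\iota^{-1}(b)$, set
\[\zeta=\delta\,w\circ\iota.\]
By (\ref{chain}), $\zeta$ is a local diffeomorphism to $\C^n$ for which
$d\zeta$ and its inverse are $O(1)$. Moreover, $d(s\circ\iota)=O(1)$ because
$Ds=0$.

Suppose that $\iota(x_0)\in R'\times Q'$, and lift through $\zeta$ the segments
in $\delta R$ that issue from $\zeta(x_0)$. A lift has length $O(\delta)$, so
$s\circ\iota$ varies along it by $O(\delta)$ and remains in $\inn Q$. The lifts
therefore stay in the compact set $\iota^{-1}(b)$, and can be continued to
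their ends. They sweep out a set $H\ni x_0$ of diameter $O(\delta)$, which
$\zeta$ maps diffeomorphically onto $\delta R$. We call $H$ a \textit{cell}, and
write $H'\subset H''\subset H$ for the parts corresponding to $\delta R'$ and
$\delta R''$.

Two cells of the same brick are images of sections of a local diffeomorphism
over the connected set $\delta R$, so they are equal or disjoint. Cells of
different bricks are disjoint. The interiors of the cells cover the compact
sets $\iota^{-1}(R'\times Q')$, and each cell meets one of these sets, so there
are finitely many cells. Every form $\mu_b\circ\iota$ is supported in the union
of the sets $\inn H'$.

\nbf{The coframe} Fix a cell $H$ with base point $x_0$. Let $(e_j')$ be the
frame obtained from $(e_j(x_0))$ by parallel transport along short geodesics
from $x_0$, and let $\Gamma$ be the matrix of $\nabla$ in this frame. Since
$\Gamma$ vanishes at $x_0$, we have on $H$
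\[e_j'=e_j+O(\delta),\qquad\Gamma=O(\delta),\qquad d\Gamma=O(1).\]
Use $(e_j')$ to identify $E|_H$ with $H\times\C^n$. Then
$\nabla\sigma=d\sigma+\Gamma\sigma$, and
\begin{equation}\label{Gs}
\Gamma\sigma=O(\delta^2),\qquad d(\Gamma\sigma)=O(\delta).
\end{equation}
Define
\[\hat\sigma=\zeta+(0,\ldots,0,\delta\,u_b\circ\iota)+\hbox{const},\]
the constant being chosen so that $\hat\sigma(x_0)=\sigma(x_0)$. Equations
(\ref{brick}), (\ref{chain}) and (\ref{sigma}) show that
$d\hat\sigma-d\sigma=O(\delta)$. Integrating along the lifted segments gives
$\hat\sigma-\sigma=O(\delta^2)$.

Let $\chi$ be a cut--off function supported in $\inn H$, with $\chi=1$ on $H''$
and $d\chi=O(1/\delta)$. A fixed function of $\zeta/\delta$ will do. Set
\[\beta=d\bigl(\sigma+\chi(\hat\sigma-\sigma)\bigr)+(1-\chi)\Gamma\sigma.\]
This form equals $\nabla\sigma$ near the boundary of $H$, and equals
$d\hat\sigma$ on $H''$. The preceding estimates and (\ref{Gs}) give
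\begin{equation}\label{beta}
\beta=\nabla\sigma+O(\delta),\qquad
d^\nabla\beta=d\bigl((1-\chi)\Gamma\sigma\bigr)+\Gamma\wedge\beta=O(\delta).
\end{equation}

We now define a smooth $E$--valued 1--form on $M$ by
\[\alpha=\left\{\begin{array}{ll}
\beta+e_n'\,(\mu_b\circ\iota)\quad&\hbox{on each cell of the brick $b$},\\[3pt]
\nabla\sigma&\hbox{outside the cells}.\end{array}\right.\]
By (\ref{A}), (\ref{sigma}) and (\ref{beta}), we have
$\alpha=A\circ\iota+O(\delta)$. Now $A$ is invertible on the compact manifold
$P$ and does not depend on $\delta$. Hence $\alpha$ is a coframe, and both
$\alpha$ and $\alpha^{-1}$ are $O(1)$. It is joined to $A\circ\iota$ by a
segment of coframes, and so is homotopic to $\alpha_0$. The associated
structure $J_1$ is thus homotopic to $J_0$, and $|J_1|_g=O(1)$.

\nbf{The torsion of $J_1$} Let $N_1$ be its Nijenhuis tensor. Lemma~1, with
(\ref{sigma}) and (\ref{beta}), shows that
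\begin{equation}\label{out}
|N_1|_g=O(\delta)\quad\hbox{outside the sets }H'.
\end{equation}
On $U_H=\inn H''$, the components of $\alpha$ in the frame $(e_j')$ are
\begin{equation}\label{in}
d\zeta^1,\ \ldots,\ d\zeta^{n-1},\qquad d\hat\sigma^n+\mu_b\circ\iota.
\end{equation}
The first $n-1$ are closed, and so is the last one outside $H'$. Thus
$\zeta^1,\ldots,\zeta^{n-1}$ are holomorphic on $U_H$, and the restriction of
$N_1$ to $U_H$ has compact support $S_H\subset H'$. These are the hypotheses of
Proposition~1.

Next, suppose that $x\in G$ lies at a distance from $\partial G$ greater than a
suitable multiple of $\delta$. If $x$ is in no cell, then
$d^\nabla\alpha=\Theta\sigma=0$ at $x$. If $x$ lies in a cell, then that cell is
contained in a geodesic ball about its base point on which $\Theta=0$. In this
case $\Gamma=0$ and $\beta$ is closed, so $N_1(x)=0$ unless $x\in S_H$. For small
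$\delta$, we conclude that
\begin{equation}\label{supp}
\supp N_1\subset G'\cup\bigcup_HS_H,
\end{equation}
where $G'$ is a closed set of volume less than $\eps/2$.

\nbf{The contraction} For any almost complex structure $J$, let $h$ be the
multiple of $g+g(J\,\cdot,J\,\cdot)$ that has the same volume form as $g$. At a
point where $|J|_g\le k$, the metric $h$ lies between $(1+k^2)^{-1}g$ and
$(1+k^2)g$, so that
\begin{equation}\label{h}
|N|_h\le(1+k^2)^{3/2}\,|N|_g.
\end{equation}
As $|J_1|_g=O(1)$, we may use (\ref{out}) and (\ref{h}) to fix $\delta$ so that
$J_1$ satisfies (i) and (ii) outside the sets $U_H$, and (\ref{supp}) holds.

The cells are now fixed, and on each of them $g$ is uniformly equivalent to the
Euclidean metric of the coordinates $\zeta$. Apply Proposition~1 in every
$U_H$, with the same value of $\Lambda$. The resulting maps, extended by the
identity, form a diffeomorphism $\psi$ of $M$ that is isotopic to the identity.
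Set $J=\psi_*J_1$. This structure is homotopic to $J_0$, and its Nijenhuis
tensor is $N=\psi_*N_1$.

Outside the sets $U_H$ nothing has changed. Inside $U_H$, the tensor $N$
vanishes off $\psi(S_H)$. On $\psi(S_H)$, we have $|N|_g\le C/\Lambda$ and
$|J|_g\le C$, and the union of these sets has volume at most $C/\Lambda$, with
$C$ independent of $\Lambda$. In view of (\ref{supp}) and (\ref{h}), all three
properties hold once $\Lambda$ is large. This proves Theorem~1.\qed

\subsection*{5.~Consequences and limitations}

The Gray--Hervella components $W_1,W_2$ of an almost Hermitian structure
$(h,J)$ are bounded by universal multiples of $|N|_h$. Any volume form
compatible with the orientation is that of some Riemannian metric, so part (ii)
of Theorem~1 can be restated without reference to $g$.

\nbf{Corollary 1} Let $(M,J_0)$ be a closed almost complex manifold with a
positive volume form $\upsilon$. Among the almost Hermitian structures $(h,J)$
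with volume form $\upsilon$ and $J$ homotopic to $J_0$, the infimum of
$\|W_1\|_{L^p}+\|W_2\|_{L^p}$ is zero for every $1\le p\le\infty$.\medbreak

This applies to the 4--manifolds of \cite{VdV}, which have no complex structure
at all. It applies equally to every even--dimensional nilmanifold and to every
closed spin 6--manifold. In particular, no obstruction to Yau's problem can take
the form of a positive lower bound for one of these norms at fixed volume.

In dimension six, $N$ may be viewed as a map $\Lambda^{1,0}\to\Lambda^{0,2}$
between bundles of rank 3. The square of the modulus of its determinant is a
non--negative 6--form that depends only on $J$. The integral of this form is
the functional studied by Bryant \cite{Br} and Verbitsky \cite{Ve} in
connection with nearly K\"ahler geometry. For any compatible metric $h$, the
form is at most a universal multiple of $|N|_h^6$ times the volume form of $h$.

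\nbf{Corollary 2} On a closed 6--manifold, the Bryant--Verbitsky functional has
infimum zero in every homotopy class of almost complex structures.\medbreak

In \cite{AGS} the metric is fixed and $J$ is required to be orthogonal. That
requirement cannot be added to Theorem~1. For a closed conformally flat almost
Hermitian manifold of dimension at least six, there are positive constants
$c_1,c_2,c_4$, depending only on the dimension, such that
\[\int_M\bigl(c_1|W_1|^2-c_2|W_2|^2+c_4|W_4|^2\bigr)=\int_M\operatorname{scal};\]
see \cite{Ga,BHS}. On a closed hyperbolic manifold, the $L^2$ norm of $N$ is
therefore bounded away from zero among orthogonal structures.

Our structures are not uniformly bounded as $\eps\to0$, or at least the proof
gives no such bound, because $\psi$ is uncontrolled in the integrable part of
each cell. The families of \cite{FSW} are also unbounded. We do not know
whether a closed manifold that admits a sequence of almost complex structures
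with $|J|_g$ bounded and $|N|_g\to0$ uniformly must be complex. Nor does the
method decide whether $N$ can always be made small in the $C^1$ norm.

\end{document}
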